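\documentclass[a4paper]{amsart}

\usepackage{amsmath,amssymb,mathtools}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\Arf}{Arf}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Quad}{Quad}

\newcommand*{\N}{\mathbb N}
\newcommand*{\Z}{\mathbb Z}
\newcommand*{\Q}{\mathbb Q}
\newcommand*{\F}{\mathbb F_2}
\newcommand*{\Zl}{\mathbb Z_{(2)}}
\newcommand*{\K}{\mathrm K}
\newcommand*{\rK}{\widetilde{\mathrm K}}
\newcommand*{\defeq}{\coloneqq}

\begin{document}
\title[Smooth manifold models for finite H-spaces]{Smooth manifold models for finite H-spaces\\in almost all dimensions}
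\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We study Browder's question whether a simply connected finite H-space has the homotopy type of a closed smooth manifold. Only the dimensions \(n\equiv2\bmod4\) are in doubt. Let \(s\) be the largest power of~\(2\) that divides \(n+2\). We show that the answer is positive, with a parallelisable manifold, if the rank~\(r\) of the H-space is at least \(8s+4\). We also prove the bound \(n\le4^{r+9}\). This answers the question in all dimensions outside a set of density zero. No form of associativity is assumed, and the homology may have torsion.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

A finite H-space is a space with the homotopy type of a finite complex and with a continuous multiplication that has a unit. Such spaces share many properties with compact Lie groups, and Browder asked whether they are always homotopy equivalent to closed smooth manifolds. Our goal is to make progress on this question without assuming anything more about the multiplication.

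Let \(X\) be a simply connected finite H-space that is not contractible. Its rational cohomology is an exterior algebra on generators of odd degree. Their number~\(r\) is the \emph{rank} of~\(X\), and the sum~\(n\) of their degrees is its \emph{dimension}. The classical results are as follows:
\begin{enumerate}
\item \(X\) satisfies Poincar\'e duality in dimension~\(n\), and its top cell splits off stably \cite{Browder:Torsion,Browder-Spanier};
\item if \(n\not\equiv2\bmod4\), then \(X\) is homotopy equivalent to a closed smooth manifold~\cite{Browder:Homotopy_type}.
\end{enumerate}
For \(n\equiv2\bmod4\), surgery leaves an obstruction in~\(\Z/2\), an Arf invariant. In the piecewise linear category it can be removed by a connected sum with a Kervaire manifold. In the smooth category it has to be computed.

Cappell and Weinberger~\cite{Cappell-Weinberger} construct topological manifold models for H-spaces with certain non-trivial fundamental groups. Bauer, Kitchloo, Notbohm and Pedersen~\cite{BKNP} prove that every finite \emph{loop space} is homotopy equivalent to a closed parallelisable smooth manifold. They use the theory of \(p\)-compact groups, which needs a classifying space and has no counterpart for general H-spaces. We proceed in two steps of a different kind.

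Section~\ref{sec:Kervaire} shows that the obstruction vanishes if the mod~\(2\) cohomology ring has enough generators. Write \(n=2k\). The obstruction is governed by a quadratic form on \(H^k(X;\F)\), which is a functional Steenrod operation. Brown and Peterson~\cite{Brown-Peterson} study this form through a decomposition of~\(\Sq^{k+1}\). We use such a decomposition to prove that the form vanishes on every class that has many factors with zero square (Proposition~\ref{pro:products}). By Borel's theorem, the middle cohomology of an H-space has a symplectic basis consisting of monomials. In each dual pair, one monomial has many factors with zero square.

Sections \ref{sec:loops} and~\ref{sec:Adams} show that an H-space of large dimension has large rank. For \(r=1\), this is a weak form of the Hopf invariant one theorem. Our argument extends the K-theoretic proof of that theorem by Adams and Atiyah~\cite{Adams-Atiyah}, which Hubbuck~\cite{Hubbuck} developed for H-spaces without torsion. There are two difficulties in general. The K-theory of~\(X\) need not be generated by primitive classes, and so we replace the projective plane of~\(X\) by a complex built from~\(\Omega X\). Moreover, torsion in the homology of~\(X\) produces error terms. We count these using the loop space theorem of Lin and Kane \cite{Lin,Kane:Implications}.

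The two steps give the following result.

\begin{theorem}
  \label{the:main}
  Let \(X\) be a simply connected finite H-space of rank \(r\ge1\) and dimension~\(n\). Let \(s\) be the largest power of~\(2\) that divides \(n+2\).
  \begin{enumerate}
  \item\label{main:rank} If \(n\equiv2\bmod4\) and \(r\ge8s+4\), then \(X\) is homotopy equivalent to a closed parallelisable smooth manifold.
  \item\label{main:bound} The dimension satisfies \(n\le4^{r+9}\).
  \end{enumerate}
  Hence \(X\) is homotopy equivalent to a closed smooth manifold whenever \(n\ge2^{16s+26}\).
\end{theorem}

For instance, \eqref{main:rank} covers all simply connected finite H-spaces of rank at least~\(36\) in dimensions \(n\equiv2\bmod8\).

\begin{corollary}
  \label{cor:main}
  The set of dimensions in which some simply connected finite H-space is not homotopy equivalent to a closed smooth manifold has density zero. For each \(t\ge1\), such H-spaces of dimension \(n\not\equiv-2\bmod2^t\) fall into at most finitely many homotopy types.
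\end{corollary}

Indeed, the condition \(n\not\equiv-2\bmod2^t\) bounds~\(s\), so that Theorem~\ref{the:main} bounds~\(n\). Thus the exceptional dimensions have upper density at most~\(2^{-t}\) for every~\(t\). And finite H-spaces of bounded dimension have only finitely many homotopy types by~\cite{Curjel-Douglas}.

We do not answer Browder's question completely. Our method says nothing if the rank is small compared to~\(s\), and this is always so for \(n=2^j-2\). We do not treat non-trivial fundamental groups either.

\section{The Kervaire form of a finite H-space}
\label{sec:Kervaire}

We first recall how the smoothing problem reduces to an Arf invariant. Then we prove a vanishing result for the quadratic form that holds for all spaces, and apply it to H-spaces. In this section, cohomology has coefficients in~\(\F\). We write \(L_m\) for the Eilenberg--Mac Lane space \(K(\Z/2,m)\) and \(\iota\) for its fundamental class.

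\subsection{The surgery obstruction}
\label{sec:surgery}

We use the following facts from \cite{Browder:Kervaire,Browder:Surgery,Brown}. The stable homotopy group \(\pi^{\mathrm s}_{2k}(L_k)\) is~\(\Z/2\). An element~\(g\) of this group is non-zero if and only if \(\Sq^{k+1}\iota\neq0\) in the mapping cone of~\(g\).

Let \(X\) be a simply connected Poincar\'e complex of dimension \(2k\ge6\) with \(k\) odd, and let \(\theta\colon S^{2k}\to X_+\) be a stable map of degree one. Then
\[
q\colon H^k(X)\to\pi^{\mathrm s}_{2k}(L_k)=\Z/2,\qquad
q(x)\defeq x\circ\theta,
\]
is a quadratic form with \(q(x+y)=q(x)+q(y)+\langle xy,[X]\rangle\). Transversality turns~\(\theta\) into a normal map of degree one from a closed framed manifold to~\(X\). Its surgery obstruction is the sum of \(\Arf(q)\) and the Kervaire invariant of that manifold. By Browder's theorem~\cite{Browder:Kervaire}, the latter is zero unless \(k+1\) is a power of~\(2\).

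A finite H-space admits such a map~\(\theta\) by~\cite{Browder-Spanier}. If its rank is positive, then its Euler characteristic is zero. A closed connected stably parallelisable manifold of even dimension with zero Euler characteristic is parallelisable~\cite{Bredon-Kosinski}. So we get:

\begin{proposition}
  \label{pro:surgery}
  Let \(X\) be a simply connected finite H-space of dimension~\(2k\), where \(k\) is odd and \(k+1\) is not a power of~\(2\). If \(\Arf(q)=0\), then \(X\) is homotopy equivalent to a closed parallelisable smooth manifold.
\end{proposition}

\subsection{Desuspension of cohomology classes}
\label{sec:desuspension}

Let \(\mathcal A^+\) be the augmentation ideal of the Steenrod algebra. Let \(B(m)\) be the left ideal of all operations that vanish on the cohomology of spaces in degrees at most~\(m\).

\begin{lemma}
  \label{lem:Adem}
  Let \(N\ge3\) be an integer that is not a power of~\(2\), and let \(d\) be the largest power of~\(2\) dividing~\(N\). Then \(\Sq^N\in\mathcal A^+\cdot B(N-1-2d)\).
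\end{lemma}

\begin{proof}
  We use induction on~\(d\). Since \(N\ge3d\), there is an Adem relation
  \[
  \Sq^d\Sq^{N-d}=\sum_{0\le c\le d/2}\binom{N-d-c-1}{d-2c}\Sq^{N-c}\Sq^c.
  \]
  The coefficient for \(c=0\) is odd because \(2d\) divides \(N-d\). The left hand side lies in \(\mathcal A^+\cdot B(N-1-2d)\). Let \(1\le c\le d/2\). The largest power~\(d'\) of~\(2\) dividing \(N-c\) is at most~\(c\), and \(N-c\) is not a power of~\(2\). The induction hypothesis gives \(\Sq^{N-c}\Sq^c\in\mathcal A^+\cdot B(N-1-2c-2d')\). This suffices because \(2c+2d'\le2d\).
\end{proof}

For \(1\le j<m\), let \(Q^j_m\) be the mapping cone of the structure map \(\Sigma^jL_{m-j}\to L_m\). There are canonical maps \(L_m\to Q_m^{j+1}\to Q_m^j\). The algebra \(H^*(L_m)\) is polynomial on the classes \(\Sq^I\iota\) with \(I\) admissible of excess less than~\(m\). This has three consequences.
\begin{enumerate}
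\item[(a)] The reduced cohomology of~\(Q^j_m\) vanishes in degrees up to \(2m-j\).
\item[(b)] The image of \(\widetilde H^*(Q^j_m)\) in \(H^*(L_m)\) is spanned by the decomposable classes and the classes \(\Sq^I\iota\) with \(I\) admissible of excess greater than \(m-j\).
\item[(c)] A class on~\(Q^j_m\) that vanishes on~\(L_m\) also vanishes on~\(Q^{j+1}_m\).
\end{enumerate}
For~(c), write the class as the coboundary of a class on \(\Sigma^jL_{m-j}\). Suspension kills products. So the restriction of that class to \(\Sigma^{j+1}L_{m-j-1}\) is a Steenrod operation applied to the fundamental class. Hence it extends to~\(L_m\), and its coboundary is zero.

\begin{lemma}
  \label{lem:relation}
  Assume that \(k+1\) is not a power of~\(2\). Let \(s\) be the largest power of~\(2\) dividing \(2k+2\), and let \(k>s+1\). Then there are homogeneous Steenrod operations \(\alpha_i\in\mathcal A^+\) and~\(\beta_i\), and classes \(\gamma_i\in\widetilde H^*(Q^{s+1}_k)\) of degree at most~\(2k\), such that
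  \[
  \Sq^{k+1}=\sum\alpha_i\beta_i,\qquad
  \gamma_i|_{L_k}=\beta_i\iota,\qquad
  \sum\alpha_i\gamma_i=0.
  \]
\end{lemma}

\begin{proof}
  Lemma~\ref{lem:Adem} gives the first equation with \(\beta_i\in B(k-s)\). Thus \(\beta_i\iota\) vanishes on \(\Sigma^sL_{k-s}\) and extends to a class~\(\gamma_i'\) on~\(Q^s_k\). The class \(\sum\alpha_i\gamma_i'\) restricts to \(\Sq^{k+1}\iota=0\) on~\(L_k\). By~(c), the pull-backs~\(\gamma_i\) of the~\(\gamma'_i\) to \(Q^{s+1}_k\) have the required properties.
\end{proof}

\begin{lemma}
  \label{lem:pairing}
  Let \(1\le j<k_1,k_2\) and \(k=k_1+k_2\). The composite of the cup product \(L_{k_1}\wedge L_{k_2}\to L_k\) with \(L_k\to Q^j_k\) factors, up to homotopy, through \(Q^j_{k_1}\wedge Q^j_{k_2}\).
\end{lemma}

\begin{proof}
  For a Euclidean space~\(V\), let \(L(V)\) be the reduced free topological \(\F\)-vector space on the sphere~\(S^V\). This is a model for \(L_{\dim V}\), and the bilinear map \(L(V_1)\wedge L(V_2)\to L(V_1\oplus V_2)\) represents the cup product~\cite{McCord}. For a subspace \(A\subseteq V\), put \(F(A,V)\defeq S^A\wedge L(V\ominus A)\). There are compatible maps \(F(A',V)\to F(A,V)\to L(V)\) for \(A\subseteq A'\).

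  Let \(V=V_1\oplus V_2\) with \(\dim V_i=k_i\). Choose \(j\)-dimensional subspaces \(A_i\subseteq V_i\) and a path of subspaces \(A_\tau\subseteq A_1\oplus A_2\), \(\tau\in[1,2]\), that joins them. The product gives maps
  \begin{align*}
    F(A_1,V_1)\wedge L(V_2)&\to F(A_1,V),\\
    L(V_1)\wedge F(A_2,V_2)&\to F(A_2,V),\\
    F(A_1,V_1)\wedge F(A_2,V_2)&\to F(A_1\oplus A_2,V)\to F(A_\tau,V).
  \end{align*}
  Let \(D\) be the double mapping cylinder formed from the three spaces on the left. The maps above combine to a map from~\(D\) to the total space of the family \(F(A_\tau,V)\), with base points identified. It covers the product \(L(V_1)\wedge L(V_2)\to L(V)\). The total space is equivalent to \(F(A_1,V)=\Sigma^jL_{k-j}\), and the mapping cone of \(D\to L(V_1)\wedge L(V_2)\) is \(Q^j_{k_1}\wedge Q^j_{k_2}\). The induced map of mapping cones is the desired factorisation.
\end{proof}

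\subsection{Products of classes with zero square}
\label{sec:products}

\begin{proposition}
  \label{pro:products}
  Assume that \(k+1\) is not a power of~\(2\), and let \(s\) be the largest power of~\(2\) dividing \(2k+2\). Let \(Y\) be a CW-complex. Let \(x\in H^k(Y)\) be a multiple of a product of \(4s+2\) homogeneous classes~\(u_j\) of positive degree with \(u_j^2=0\). Then \(x\circ\theta=0\) in \(\pi^{\mathrm s}_{2k}(L_k)\) for every stable map \(\theta\colon S^{2k}\to Y_+\).
\end{proposition}

\begin{proof}
  Write \(x=x_1x_2\), where each~\(x_i\) is a multiple of a product of \(2s+1\) of the classes~\(u_j\). Let \(k_i\) be the degree of~\(x_i\) and put \(Q_i\defeq Q^{s+1}_{k_i}\). We claim that
  \[
  f_i\colon Y_+\xrightarrow{x_i}L_{k_i}\to Q_i
  \]
  induces zero on reduced cohomology in degrees up to \(2k_i+s+1\).

  By~(b), there are two kinds of classes to consider. A decomposable monomial in this range is mapped to a multiple of \(\Sq^Ix_i\cdot\Sq^Jx_i\) with \(|I|+|J|\le s+1\). Expand this by the Cartan formula. In each term, some~\(u_j\) is left unchanged in both factors. So each term is zero. An admissible monomial of excess at least \(k_i-s\) is mapped to \(\Sq^{|w|-\varepsilon}w\) with \(w=\Sq^Ix_i\) and \(0\le\varepsilon\le s\). Its degree is \(2k_i+2|I|-\varepsilon\), so that \(|I|\le s\). Hence each term of~\(w\) has at least \(s+1\) unchanged factors~\(u_j\). When we apply \(\Sq^{|w|-\varepsilon}\) to a product, the Cartan formula and instability leave only terms in which all but at most~\(\varepsilon\) of the factors are squared. So these terms vanish as well. This proves the claim.

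  Now pass to suspension spectra. A basis of the reduced cohomology of~\(Q_i\) in degrees up to \(2k_i+s+1\) defines a map from~\(Q_i\) to a finite product of Eilenberg--Mac Lane spectra. Let \(Q'_i\) be its fibre. Then \(f_i\) lifts to~\(Q_i'\), and \(Q'_i\to Q_i\) is zero on cohomology in degrees up to \(2k_i+s+1\). By~(a), the cohomology of~\(Q_i\) vanishes below degree \(2k_i-s\), and that of~\(Q'_i\) vanishes below degree \(2k_i-s-1\). The K\"unneth formula now shows that both maps in
  \[
  Q'_1\wedge Q'_2\to Q'_1\wedge Q_2\to Q_1\wedge Q_2
  \]
  are zero on cohomology in degrees up to~\(2k\). Let \(g\defeq x\circ\theta\), and let \(\bar g\) be its composite with \(L_k\to Q^{s+1}_k\). By Lemma~\ref{lem:pairing}, \(\bar g\) factors as
  \[
  S^{2k}\xrightarrow{g_1}Q'_1\wedge Q_2\xrightarrow{g_2}Q^{s+1}_k,
  \]
  where both \(g_1\) and~\(g_2\) are zero on cohomology in degrees up to~\(2k\).

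  We get maps of mapping cones \(C_{g_1}\to C_{\bar g}\leftarrow C_g\). In degrees up to~\(2k\), the cohomology of each cone injects into that of the target of the map. The classes~\(\gamma_i\) from Lemma~\ref{lem:relation} extend to~\(C_{\bar g}\), and there \(\sum\alpha_i\gamma_i\) is a multiple of the class of the new \((2k+1)\)-cell. The pull-back of this cell class to~\(C_{g_1}\) is non-zero because \(g_1^*=0\). The pull-backs of the~\(\gamma_i\) to~\(C_{g_1}\) are zero because \(g_2^*\gamma_i=0\). So \(\sum\alpha_i\gamma_i=0\) on~\(C_{\bar g}\). On~\(C_g\), this equation becomes \(\Sq^{k+1}\iota=\sum\alpha_i\beta_i\iota=0\). Thus \(g=0\).
\end{proof}

\subsection{Vanishing of the Arf invariant}
\label{sec:Arf}

\begin{theorem}
  \label{the:generators}
  Let \(X\) be a simply connected finite H-space of dimension \(n\equiv2\bmod4\), and let \(s\) be the largest power of~\(2\) dividing \(n+2\). If the algebra \(H^*(X;\F)\) needs at least \(8s+4\) generators, then \(X\) is homotopy equivalent to a closed parallelisable smooth manifold.
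\end{theorem}

\begin{proof}
  Borel's theorem, which needs no coassociativity (see~\cite{Milnor-Moore}), gives an algebra isomorphism
  \[
  H^*(X)\cong\bigotimes_{i=1}^\ell\F[x_i]/(x_i^{h_i}),
  \]
  where each \(h_i\ge2\) is a power of~\(2\). By assumption, \(n\ge\ell\ge8s+4\). So \(n+2\) is not a power of~\(2\).

  The only monomial of degree \(n=2k\) is \(\prod x_i^{h_i-1}\). Thus two monomials \(x^e\) and~\(x^{e'}\) of degree~\(k\) have a non-zero product if and only if \(e_i+e'_i=h_i-1\) for all~\(i\). The monomials of degree~\(k\) therefore form a symplectic basis, and
  \[
  \Arf(q)=\sum_{\{e,e'\}}q(x^e)\,q(x^{e'}),
  \]
  where the sum runs over the dual pairs. In a dual pair, for each~\(i\) exactly one of \(e_i\) and~\(e'_i\) is at least \(h_i/2\). So one of the two monomials is divisible by the product of at least \(\ell/2\ge4s+2\) of the classes \(x_i^{h_i/2}\). These have zero square. By Proposition~\ref{pro:products}, each summand in \(\Arf(q)\) vanishes. Now apply Proposition~\ref{pro:surgery}.
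\end{proof}

The number of generators is at least the rank. We will recover this known fact in Proposition~\ref{pro:counts}. So Theorem~\ref{the:generators} implies Theorem~\ref{the:main}.\eqref{main:rank}.

\section{The homology and K-theory of the loop space}
\label{sec:loops}

From now on, \(X\) is a simply connected finite H-space of rank \(r\ge1\) with multiplication~\(\mu\). We may assume that the base point is a strict unit. Put \(\Omega\defeq\Omega X\). Complex K-theory is always localised at~\(2\).

This section collects the information about~\(\Omega\) that enters the dimension bound. The method goes back to Browder and Clark \cite{Browder:Differential,Clark} (see also~\cite{Kane:Book}). We include proofs because we need precise counts and may not assume associativity. The deep input is the following theorem.

\begin{theorem}[Lin~\cite{Lin}, Kane~\cite{Kane:Implications}]
  \label{the:Lin-Kane}
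  For a simply connected finite H-space~\(X\), the algebra \(H^*(X;\F)\) has no indecomposables of even degree, and the groups \(H_*(\Omega X;\Z)\) and \(\K^*(X)\) have no \(2\)-torsion.
\end{theorem}

The Pontryagin ring \(H_*(\Omega;\Zl)\) is thus free and concentrated in even degrees. It is commutative because \(X\) is an H-space. We say that classes of degree~\(2w\) have \emph{weight}~\(w\). By Borel's theorem, \(H_*(\Omega;\F)\) is a tensor product of algebras of the form \(\F[u]\) or \(\F[u]/(u^{2^e})\). We call the elements~\(u\) its \emph{generators} and the powers~\(u^{2^e}\) its \emph{relations}. Let \(g(w)\) and~\(\rho(w)\) be the numbers of generators and relations of weight~\(w\). Let \(a(w)\) be the number of exterior generators of \(H^*(X;\Q)\) of degree \(2w+1\). The rational and mod~\(2\) Poincar\'e series of~\(\Omega\) agree. Hence
\begin{equation}
  \label{eq:agr}
  a(w)=g(w)-\rho(w).
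\end{equation}

\subsection{The bar spectral sequence}
\label{sec:bar}

Let \(h\) be mod~\(2\) homology or \(\Z/2\)-graded mod~\(2\) K-homology, and put \(A\defeq h_*(\Omega)\). The bar spectral sequence~\cite{Rothenberg-Steenrod} converges from \(\Tor^A(\F,\F)\) to \(h_*(X)\). The diagonal and~\(\mu\) make it a spectral sequence of Hopf algebras. We use its dual, which has \(E_2=\Ext_A(\F,\F)\).

In the K-theory case, we assume for the moment that \(A\) is finitely generated and that its completion at the augmentation ideal agrees with that of a finite tensor product of algebras \(\F[u]\) and \(\F[u]/(u^{2^e})\). In both cases, the Hopf algebra~\(E_2\) is then a tensor product of factors
\[
\Lambda(x)\ \text{ for }\F[u],\qquad
\F[x]\ \text{ for }\F[u]/(u^2),\qquad
\Lambda(x)\otimes\F[t]\ \text{ for }\F[u]/(u^{2^e}),\ e\ge2.
\]
Here \(x\) and~\(t\) are primitive, of filtration \(1\) and~\(2\). In the second factor we put \(t\defeq x^2\). Let \(V\) and~\(T\) be the spans of all the classes \(x\) and~\(t\), respectively.

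\begin{lemma}
  \label{lem:bar}
  The spaces \(V\) and~\(T\) are finite-dimensional. There are homogeneous bases \(t_1,\dotsc,t_d\) of~\(T\) and \(x_1,\dotsc,x_d,x'_1,\dotsc,x'_{d'}\) of~\(V\) and integers \(k_i\ge1\) with the following properties. A differential maps \(x_i\) to~\(t_i^{2^{k_i}}\). The algebra~\(E_\infty\) is a free module over \(\F[t_1,\dotsc,t_d]/(t_i^{2^{k_i}})\) on the square-free monomials in the~\(x_j'\). The squares of the~\(x_j'\) lie in~\(T\).
\end{lemma}

\begin{proof}
  We show by induction that each page has the following form. It is generated by~\(T\) and a subspace \(V'\subseteq V\). It is free on the square-free monomials in a basis of~\(V'\) over the quotient of the symmetric algebra on~\(T\) by the powers \(t_i^{2^{k_i}}\) that have been hit so far. This holds for~\(E_2\).

  Such a page is primitively generated. So its primitives are spanned by~\(V'\) and the \(2^k\)th powers of elements of~\(T\). Differentials preserve primitives. They raise the filtration by an odd number, at least~\(3\), because \(A\) is even. Hence they vanish on~\(T\). A non-zero differential maps each element of~\(V'\) to the \(2^k\)th power of an element of~\(T\), where \(k\ge1\) depends only on the page and exceeds all earlier~\(k_i\). A basis of a complement of its kernel in~\(V'\) is therefore mapped to the \(2^k\)th powers of elements of~\(T\) that are linearly independent modulo the earlier~\(t_i\). These powers form a regular sequence in the subalgebra generated by~\(T\) and the kernel, and the page is the Koszul complex of this sequence. So the next page has the same form.

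  Finally, \(E_\infty\) is finite-dimensional because \(X\) is finite, and it contains~\(T\). So \(T\) is finite-dimensional, all its elements become nilpotent, and only a finite-dimensional subspace of~\(V\) survives.
\end{proof}

\subsection{Generators and relations}
\label{sec:counts}

\begin{proposition}
  \label{pro:counts}
  There are integers \(v(w)\ge0\) with \(\sum v(w)=r\) and the following properties.
  \begin{enumerate}
  \item\label{counts:gens} The generators of \(H_*(\Omega;\F)\) consist of \(v(w)\) generators of weight~\(w\) for each~\(w\), together with one further generator for each relation. If the relation has weight~\(D\), then this generator has odd weight at least \(2D+1\).
  \item\label{counts:rels} We have \(\rho(w)=0\) for odd~\(w\), and \(\rho(2w)\le v(w)\) for all~\(w\). In particular, there are at most~\(r\) relations.
  \end{enumerate}
  Furthermore, the algebra \(H^*(X;\F)\) needs at least~\(r\) generators.
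\end{proposition}

\begin{proof}
  Apply Lemma~\ref{lem:bar} to mod~\(2\) homology. A generator of weight~\(w\) gives a class in~\(V\) of total degree \(2w+1\). A relation of weight~\(D\) gives a class in~\(T\) of total degree \(2D+2\). Let \(v(w)\) be the number of classes~\(x'_j\) of degree \(2w+1\). A differential \(x_i\mapsto t_i^{2^{k_i}}\) forces \(w+1=2^{k_i}(D+1)\). This proves~\eqref{counts:gens}, and then \(\sum v(w)=r\) by~\eqref{eq:agr}.

  By Theorem~\ref{the:Lin-Kane}, the classes in~\(T\) represent decomposable elements of \(H^*(X;\F)\). So they are sums of products of two of the~\(x_j'\) in~\(E_\infty\). The square-free products are linearly independent modulo~\(T\). Hence \(T\) is spanned by the squares of the~\(x'_j\). This gives~\eqref{counts:rels}. The part of~\(E_\infty\) of filtration~\(1\) has dimension~\(r\) and is a quotient of the indecomposables of \(H^*(X;\F)\). This gives the last claim.
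\end{proof}

\subsection{The suspension map in K-theory}
\label{sec:suspension}

Let \(R\defeq\K_0(\Omega)\), and let \(\bar R\) be its augmentation ideal. The skeleta of~\(\Omega\) filter the commutative Hopf algebra~\(R\) by submodules~\(R_f\) with \(R_f/R_{f-1}=H_{2f}(\Omega;\Zl)\). We have \(\rK^0(\Omega)=\Hom(\bar R,\Zl)\). Put
\[
M\defeq(\bar R/\bar R^2)/\text{torsion},\qquad
P\defeq\Hom(M,\Zl)\subseteq\rK^0(\Omega).
\]
The algebra~\(R\) is finitely generated by Proposition~\ref{pro:counts}. The module~\(P\) consists of the primitive classes. The Chern character identifies \(P\otimes\Q\) with the primitives in \(H^*(\Omega;\Q)\), which have dimension~\(a(w)\) in weight~\(w\). So \(M\) and~\(P\) are free of rank~\(r\). The evaluation map \(\Sigma\Omega\to X\) induces the suspension map \(\sigma\colon\K^{-1}(X)\to P\).

\begin{proposition}
  \label{pro:suspension}
  The ring \(\K^*(X)\) is an exterior algebra on \(r\) odd classes, which \(\sigma\) maps to a basis of~\(P\).
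\end{proposition}

\begin{proof}
  The algebra \(R/2\) is finitely generated and has Krull dimension~\(r\), since this holds for its associated graded algebra. It is the coordinate ring of a group scheme over~\(\F\). By the structure theorem for such group schemes \cite[III, \S3, no.~6]{Demazure-Gabriel}, its completion at the augmentation ideal has the form \(\F[[u_1,\dotsc,u_{d+r}]]/(u_1^{2^{e_1}},\dotsc,u_d^{2^{e_d}})\) with \(e_i\ge1\). So Lemma~\ref{lem:bar} applies with \(d'=r\). It shows that the mod~\(2\) K-theory of~\(X\) has dimension at least \(2^{r+d}\). This dimension is~\(2^r\) because \(\K^*(X)\) is torsion-free. Thus \(d=0\).

  Since \(R\) is torsion-free, it follows that \(R\) is regular at the maximal ideal \((2,\bar R)\), and that \(\bar R\) is generated there by a regular sequence of length~\(r\). Hence \(\Ext_R(\Zl,\Zl)\) is the exterior algebra on \(\Ext^1_R(\Zl,\Zl)=P\). This is the \(E_2\)-page of the bar spectral sequence for \(\K^*(X)\). It is free of the same rank as \(\K^*(X)\), and so the spectral sequence collapses. Thus its edge map~\(\sigma\) is surjective, and lifts of a basis of~\(P\) generate \(\K^*(X)\). These lifts anticommute, and their squares vanish because there is no torsion. By comparing ranks, there are no further relations.
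\end{proof}

Let \(M_f\) be the image of \(\bar R\cap R_f\) in~\(M\). Let \(P_{>f}\) be its annihilator in~\(P\). This is the direct summand of all classes whose Chern character has only components of weight greater than~\(f\). Its rank is \(\sum_{w>f}a(w)\). Put \(\rho_{>f}\defeq\sum_{w>f}\rho(w)\).

\begin{lemma}
  \label{lem:splitting}
  For each~\(f\), there are mutually dual decompositions \(M=M'\oplus M''\oplus M'''\) and \(P=P'\oplus P''\oplus P_{>f}\) such that \(M'\subseteq M_f\) and \(P''\) has rank at most~\(\rho_{>f}\).
\end{lemma}

\begin{proof}
  Lifts of the generators of \(H_*(\Omega;\F)\) generate the algebra~\(R\). So \(M/M_f\) is generated by \(\sum_{w>f}g(w)\) elements. Its rank is \(\sum_{w>f}a(w)\). By~\eqref{eq:agr}, its torsion submodule needs at most \(\rho_{>f}\) generators. Now apply the elementary divisor theorem to \(M_f\subseteq M\). Let \(M'\), \(M''\) and~\(M'''\) be spanned by the basis vectors whose elementary divisors are units, non-zero non-units, and zero, respectively.
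\end{proof}

\section{Adams operations and the dimension bound}
\label{sec:Adams}

The argument of Adams and Atiyah compares two properties of the operation~\(\psi^2\). It is congruent to the square modulo~\(2\), and it is divisible by a high power of~\(2\) on classes of high weight. We need a space on which all classes in~\(P\) have non-zero squares, and a lattice in its K-theory that involves only few weights. We construct these first, and then compare the two properties.

\subsection{A substitute for the projective plane}
\label{sec:plane}

For a pointed connected space~\(Y\), let \(F(Y)\) be the homotopy fibre of the evaluation map \(\Sigma\Omega Y\to Y\). Ganea's space is the mapping cone
\[
G(Y)\defeq\Sigma\Omega Y\cup CF(Y),
\]
with its canonical map to~\(Y\). The fibre \(F(Y)\) is equivalent to the join \(\Omega Y*\Omega Y\) (see~\cite{Ganea}). We use two constructions that involve no choices and are therefore functorial.

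First, \(G(Y)\) arises from a point by attaching two cones. Sliding along the cone lines deforms the threefold diagonal of \(G(Y)\) into the fat wedge. This gives a natural nullhomotopy of the composite
\begin{equation}
  \label{eq:null}
  G(Y)\to Y\xrightarrow{\Delta_3}Y^{\wedge3},
\end{equation}
where \(\Delta_3\) is the reduced diagonal.

Secondly, let \(W_i\defeq\Sigma\Omega Y_i\) for \(i=1,2\). The product \(W_1\times W_2\) is the mapping cone of the Whitehead map \(\Omega Y_1*\Omega Y_2\to W_1\vee W_2\). Map \(W_1\vee W_2\) to \(\Sigma\Omega(Y_1\times Y_2)\) along the axes. The images of the cone lines in \(Y_1\times Y_2\) lift the Whitehead map to \(F(Y_1\times Y_2)\). So we get a natural map
\begin{equation}
  \label{eq:axial}
  W_1\times W_2\to G(Y_1\times Y_2)
\end{equation}
over \(Y_1\times Y_2\).

Put \(W\defeq\Sigma\Omega\), \(S\defeq W\wedge W\) and \(G\defeq G(X)\). Composing~\eqref{eq:axial} with \(G(\mu)\) gives a map \(W\times W\to G\) that is the inclusion of~\(W\) on both axes. Let \(C\) be the mapping cone of its Hopf construction \(\Sigma S\to\Sigma G\). Then \(C\) is filtered by \(\Sigma W\subseteq\Sigma G\subseteq C\), with successive quotients
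\begin{equation}
  \label{eq:cells}
  \Sigma^2\Omega,\qquad\Sigma^3(\Omega\wedge\Omega),\qquad\Sigma^4(\Omega\wedge\Omega).
\end{equation}
Stably and \(2\)-locally, these have only even, only odd and only even cells, respectively. Bott periodicity gives maps
\[
\rK^0(\Omega\wedge\Omega)\xrightarrow{j}\rK^0(C)\to\rK^0(\Omega).
\]
We view elements of \(\rK^0(\Omega\wedge\Omega)\) as bilinear forms on~\(\bar R\). The quotient by the skew-symmetric forms is the module \(\Quad(\bar R)\) of \(\Zl\)-valued quadratic forms on~\(\bar R\). It contains \(\Quad(M)\), which is spanned by the products of two linear forms in~\(P\). Let \(\Gamma\) be the preimage of~\(P\) in \(\rK^0(C)\), divided by the image of the skew-symmetric forms under~\(j\). The Adams operations act on~\(\Gamma\).

\begin{lemma}
  \label{lem:Gamma}
  There is an exact sequence
  \[
  0\to\Quad(\bar R)\xrightarrow{j}\Gamma\to P\to0,
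  \]
  and \(\psi^kj=k^2j\psi^k\). If \(y\in\Gamma\) lifts \(\eta\in P\), then
  \begin{equation}
    \label{eq:square}
    \psi^2y\equiv j(\eta^2)\mod2\Gamma,
  \end{equation}
  where \(\eta^2\) is the quadratic form \(u\mapsto\eta(u)^2\).
\end{lemma}

\begin{proof}
  By~\eqref{eq:cells}, \(\rK^0(C)\to\rK^0(\Sigma G)\) is surjective and \(\rK^0(\Sigma G)\to\rK^0(\Sigma W)\) is injective. The image of the second map contains~\(P\) by Proposition~\ref{pro:suspension}. For exactness, it remains to show that the kernel of~\(j\) on bilinear forms consists of skew-symmetric forms.

  This kernel is the image of \(\rK^0(G)\) in \(\rK^0(S)\). Since \(\rK^0(W)=0\), all classes on~\(G\) come from \(G/W=\Sigma F(X)\). The induced map \(S\to\Sigma F(X)\) is the suspension of a lift \(\varphi\colon\Omega*\Omega\to F(X)\) of the Whitehead square \(\Omega*\Omega\to W\). Such a lift is unique up to homotopy because \(\Omega*\Omega\) is a suspension and \(\Omega W\to\Omega\) has a section. The Whitehead square is invariant under the flip of \(\Omega*\Omega\). Hence so is~\(\varphi\), up to homotopy. Thus the image of \(\rK^0(G)\) is fixed by the flip of \(S=S^2\wedge\Omega\wedge\Omega\). This flip has degree~\(-1\) on~\(S^2\), and so the image consists of skew-symmetric forms.

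  The formula for \(\psi^kj\) comes from the fourfold suspension in~\eqref{eq:cells}. The cup product formula for the mapping cone of a Hopf construction~\cite{Thomas} gives \(y^2=\pm j(\eta\otimes\eta)\) in \(\rK^0(C)\). Now \eqref{eq:square} follows from \(\psi^2y=y^2-2\lambda^2y\). Here \(\lambda^2y\) restricts to an element of~\(P\) because \(\rK^0(\Omega)/P\) is torsion-free.
\end{proof}

The proof of exactness also works in rational cohomology. Hence the Chern character embeds~\(\Gamma\) into the product of the groups \(H^{2e}(C;\Q)\), each divided by the image of the skew-symmetric classes. The \emph{component of weight}~\(e\) of an element of~\(\Gamma\) is its image in the \(e\)th factor, where \(\psi^k\) acts by~\(k^e\). The map~\(j\) raises weights by~\(2\), and \(\Gamma\to P\) lowers them by~\(1\).

\begin{lemma}
  \label{lem:high_lift}
  Every \(\eta\in P_{>e}\) has a lift in~\(\Gamma\) whose components of weight at most \(e+1\) vanish.
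\end{lemma}

\begin{proof}
  Use a stable \(2\)-local cell structure on~\(C\) with the cells described after~\eqref{eq:cells}, and restrict everything to skeleta of dimension \(2e+3\). Let \(y\in\rK^0(C)\) lift~\(\eta\). It vanishes on the skeleton of~\(\Sigma W\). Then it vanishes on the skeleton of~\(\Sigma G\), since the additional cells are odd. So its restriction to the skeleton of~\(C\) comes from a class on the skeleton of \(\Sigma^4(\Omega\wedge\Omega)\). That class extends to a class~\(b\) on all of \(\Sigma^4(\Omega\wedge\Omega)\), whose cells are even. The lift \(y-j(b)\) vanishes on the skeleton of~\(C\), as required.
\end{proof}

\subsection{A lattice of finite rank}
\label{sec:lattice}

The module~\(\Gamma\) involves infinitely many weights. If \(\K^*(X)\) were primitively generated, then the projective plane would give a submodule that is an extension of~\(P\) by \(\Quad(M)\). In general, we lose only a factor of~\(2\).

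\begin{proposition}
  \label{pro:lattice}
  There is a \(\psi^3\)-invariant submodule \(\Gamma_0\subseteq\Gamma\) whose image in~\(P\) contains~\(2P\) and which satisfies \(\Gamma_0\cap j\Quad(\bar R)=j\Quad(M)\).
\end{proposition}

\begin{proof}
  We work with suspension spectra. This is allowed because \(\psi^3\) is a stable operation after localising at~\(2\). Let \(N\) be the fibre of the stable map
  \[
  (p_1,p_2,\Delta_3)\colon X\times X\to A\defeq X\vee X\vee(X\times X)^{\wedge3},
  \]
  where \(p_1\) and~\(p_2\) are the projections. The spectrum~\(S\) is the fibre of the two projections \(W\times W\to W\vee W\). By \eqref{eq:null} and~\eqref{eq:axial}, the composite \(S\to W\times W\to X\times X\) lifts to a map \(S\to N\). This lift does not involve~\(\mu\), and it is natural for pointed maps in each of the two factors~\(X\).

  Let \(U\) be the mapping cone of \(N\to X\times X\xrightarrow{\mu}X\). Equivalently, \(U\) is the homotopy pushout of \(X\leftarrow X\times X\to A\). Since \(\Sigma^{-1}C\) is the mapping cone of \(S\to G\), the maps \(S\to N\) and \(G\to X\) induce a map \(\Sigma^{-1}C\to U\). The map~\(\Delta_3\) on~\(X\) and the map~\(\mu^{\wedge3}\) on the third summand of~\(A\) induce a map \(U\to X^{\wedge3}\). The composite
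  \begin{equation}
    \label{eq:composite}
    \Sigma^{-1}C\to U\to X^{\wedge3}
  \end{equation}
  is nullhomotopic. Indeed, it is given by the map~\eqref{eq:null} on~\(G\) and a nullhomotopy on~\(S\). By naturality for~\(\mu\), that nullhomotopy is the restriction of the one on~\(G\).

  Let \(I\) and~\(J\) be the augmentation ideals of the exterior algebras \(\K^*(X)\) and \(\K^*(X\times X)\). A class \(z\in\K^{-1}(U)\) restricts to a class~\(\xi\) on~\(X\) and to a triple \((\xi_1,\xi_2,\delta)\) on~\(A\), with \(\delta\in J^{\otimes3}\). These classes are odd and satisfy
  \begin{equation}
    \label{eq:MV}
    \mu^*\xi=p_1^*\xi_1+p_2^*\xi_2+\Delta_3^*\delta,
  \end{equation}
  where \(\Delta_3^*\) is the multiplication map. By the Mayer--Vietoris sequence, every solution of~\eqref{eq:MV} comes from some~\(z\). The image of~\(z\) in \(\rK^0(C)\) gives an element of~\(\Gamma\) that lifts~\(\sigma\xi\). Call \(z\) \emph{good} if the image~\(\bar\delta\) of~\(\delta\) in \((J/J^2)^{\otimes3}\) is a skew-symmetric tensor. The good classes form a \(\psi^3\)-invariant submodule. Let \(\Gamma_0\) be the sum of its image in~\(\Gamma\) and \(j\Quad(M)\).

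  Let \(\xi\in\K^{-1}(X)\). The class \(\mu^*\xi-p_1^*\xi-p_2^*\xi\) is odd and lies in~\(J^2\). So it lies in~\(J^3\). By antisymmetrising, six times any odd element of~\(J^3\) is of the form \(\Delta_3^*\delta\) with skew-symmetric~\(\bar\delta\). Hence \(6\xi\) comes from a good class. Since \(3\) is invertible and \(\sigma\) is surjective, the image of~\(\Gamma_0\) contains~\(2P\).

  Now let \(z\) be a good class with \(\sigma\xi=0\). Its image in~\(\Gamma\) is \(j(b)\) for some \(b\in\Quad(\bar R)\), and we must show that \(b\) factors through~\(M\). For this we may replace \(z\) by~\(6z\). The odd class~\(\xi\) is decomposable, so that it lies in~\(I^3\). After the replacement, \(\xi\) is therefore the product of a tensor in \(I^{\otimes3}=\rK^*(X^{\wedge3})\) whose image in \((I/I^2)^{\otimes3}\) is skew-symmetric. The pull-back of this tensor to~\(U\) is good. It restricts to~\(\xi\) on~\(X\), and it vanishes on~\(C\) by~\eqref{eq:composite}. Subtracting it, we may assume \(\xi=0\). Then \(z\) comes from a class \(\tau\in\K^0(N)\), and \(b\) is, up to a sign, the quadratic form given by the restriction of~\(\tau\) to~\(S\). We claim that the Chern character of this restriction is a sum of tensor products of two primitive classes on~\(\Omega\). This will finish the proof.

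  To compute rational cohomology, replace both factors~\(X\) by a product of spaces \(K(\Q,2w_i+1)\). The group \((\Q^\times)^{2r}\) acts by rescaling the \(2r\) exterior generators of \(H^*(X\times X;\Q)\). By naturality, it acts on the cohomology of \(A\), \(N\) and~\(S\), compatibly with the maps between them. The generalised eigenspaces are indexed by \(e\in\N^{2r}\). Put \(|e|\defeq\sum e_i\) and \(\lVert e\rVert\defeq\sum e_i(2w_i+1)\). The rational cohomology of~\(\Omega\) is polynomial on primitive classes of degrees~\(2w_i\). So the eigenspace for~\(e\) in the reduced cohomology of~\(S\) lies in degree \(\lVert e\rVert-|e|+2\), and it is zero unless \(e\) involves generators from both factors. By the exact sequence
  \[
  \widetilde H^p(X\times X;\Q)\to H^p(N;\Q)\to H^{p+1}(A;\Q),
  \]
  the eigenspace for~\(e\) in \(H^*(N;\Q)\) lies in degrees \(\lVert e\rVert\) and \(\lVert e\rVert-1\). In the second degree, it injects into \(H^*(A;\Q)\). So the \(e\)-component of~\(\tau\) can contribute on~\(S\) only if \(e\) involves both factors and either \(|e|=2\), or \(|e|=3\) and the component is non-zero on~\(A\). In the second case, its image on~\(A\) is the \(e\)-component of~\(\bar\delta\). This tensor is skew-symmetric. Its product is zero by~\eqref{eq:MV}, because \(\xi=0\) and \(e\) involves both factors. Multiplication in an exterior algebra over~\(\Q\) is injective on skew-symmetric tensors. So the second case does not occur, and only \(|e|=2\) contributes. This proves the claim.
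\end{proof}

\subsection{Counting generators of high weight}
\label{sec:counting}

Let \(m\) be the largest weight with \(a(m)\neq0\), and put
\[
c\defeq\lfloor2r^2(3+\log_2m)\rfloor.
\]
The space \(\Gamma_0\otimes\Q\) is finite-dimensional and \(\psi^3\)-invariant. So it contains the components of all its elements. By Proposition~\ref{pro:lattice}, it involves at most \(r+r(r+1)/2\le2r^2\) weights, all between \(2\) and \(2m+2\). The projection to weight~\(e\) is the product of the operators \((\psi^3-3^{e'})/(3^e-3^{e'})\) over the other weights~\(e'\). The \(2\)-adic valuation of \(3^e-3^{e'}\) is at most \(2+\log_2|e-e'|\le3+\log_2m\). Hence
\begin{equation}
  \label{eq:denominators}
  \text{all components of an element of \(\Gamma_0\) lie in \(2^{-c}\Gamma_0\).}
\end{equation}

\begin{proposition}
  \label{pro:inequality}
  For every integer \(f\ge2c\),
  \[
  \sum_{w\ge2f+2}a(w)\le\rho_{>f}.
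  \]
\end{proposition}

\begin{proof}
  Decompose \(M\) and~\(P\) as in Lemma~\ref{lem:splitting}. Let \(M_0'\subseteq M\) be the common kernel of the linear forms in \(\psi^2(P'')\). It is a direct summand of corank at most~\(\rho_{>f}\). We claim that every \(\eta\in P_{>2f+1}\) takes only even values on~\(M_0'\). Since \(P_{>2f+1}\) is a direct summand of~\(P\), its reduction modulo~\(2\) then embeds into the annihilator of~\(M_0'\) in \(P/2P\). This gives the inequality.

  By Lemma~\ref{lem:high_lift}, \(\eta\) has a lift \(y\in\Gamma\) without components of weight at most \(2f+2\). By Proposition~\ref{pro:lattice}, \(2\eta\) has a lift \(y_0\in\Gamma_0\). Then
  \[
  y_0=2y+j(b)\qquad\text{for some }b\in\Quad(\bar R).
  \]
  The sum of the components of~\(y_0\) of weight at most \(2f+2\) lies in \(2^{-c}\Gamma_0\) and maps to zero in \(P\otimes\Q\). So it is equal to \(j(\lambda)\) for some \(\lambda\in2^{-c}\Quad(M)\). The forms \(\lambda\) and~\(b\) have the same components in weights up to~\(2f\). Hence they agree on \(\bar R\cap R_f\). Thus \(\lambda\) takes values in~\(\Zl\) on~\(M_f\), and in particular on~\(M'\).

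  Write \(\lambda\) as a quadratic polynomial in a basis adapted to \(P=P'\oplus P''\oplus P_{>f}\), and sort its terms:
  \[
  \lambda=\lambda_1+\lambda_2+\lambda_3,\qquad
  \lambda_1\in P'\cdot P',\quad
  \lambda_2\in2^{-c}P''\cdot P,\quad
  \lambda_3\in2^{-c}P_{>f}\cdot P.
  \]
  Here \(\lambda_1\) has no denominator because it is the restriction of~\(\lambda\) to~\(M'\). The element
  \[
  y_1\defeq y_0-j(\lambda_1)-j(\lambda_2)=\bigl(y_0-j(\lambda)\bigr)+j(\lambda_3)
  \]
  lies in \(2^{-c}\Gamma_0\) and has only components of weight at least \(f+2\). By~\eqref{eq:denominators}, these lie in \(2^{-2c}\Gamma_0\). Hence \(\psi^2y_1\in2^{f+2-2c}\Gamma_0\subseteq4\Gamma\). Since \(\psi^2j=4j\psi^2\), we get
  \[
  2\psi^2y=\psi^2y_1+4j\psi^2(\lambda_1-b)+4j\psi^2\lambda_2\in4j\psi^2\lambda_2+4\Gamma.
  \]
  Divide by~\(2\) and use~\eqref{eq:square}. Since \(P\) is torsion-free, the result is
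  \[
  \eta^2-2\psi^2\lambda_2\in2\Quad(\bar R).
  \]
  The operation~\(\psi^2\) is multiplicative. So \(\psi^2\lambda_2\) is a rational linear combination of products with one factor in \(\psi^2(P'')\), and it vanishes on~\(M_0'\). Therefore \(\eta(u)^2\) is even for all \(u\in M_0'\), as claimed.
\end{proof}

\subsection{Proof of the dimension bound}
\label{sec:bound}

\begin{proof}[Proof of Theorem~\textup{\ref{the:main}}]
  Statement~\eqref{main:rank} follows from Theorem~\ref{the:generators} and Proposition~\ref{pro:counts}. We prove~\eqref{main:bound}.

  Let \(f\defeq2c\). By Proposition~\ref{pro:counts}, the relations of weight greater than~\(f\) give \(\rho_{>f}\) generators of odd weight at least \(2f+3\), none of which is counted by~\(v\). By~\eqref{eq:agr} and the same proposition, \(a(w)=g(w)\) for odd~\(w\) and \(a(w)=v(w)-\rho(w)\) for even~\(w\). So these \(\rho_{>f}\) generators already exhaust the bound in Proposition~\ref{pro:inequality}. For \(w\ge2f+2\), it follows that \(v(w)=0\) if \(w\) is odd and \(a(w)=0\) if \(w\) is even. In both cases, \(v(w)=\rho(w)\). Hence
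  \[
  \rho(2w)\le\rho(w)\qquad\text{for all }w\ge2f+2.
  \]
  All relations have even weight. So a relation of weight \(D\ge2^r(2f+2)\) would force relations of weights \(D,D/2,\dotsc,D/2^r\). But there are at most~\(r\) relations. Hence \(\rho_{>f'}=0\) for \(f'\defeq2^r(2f+2)-1\). Proposition~\ref{pro:inequality} for~\(f'\) now gives
  \[
  m\le2f'+1<2^{r+2}(f+1)\le2^{r+4}r^2(4+\log_2m).
  \]
  Since \(4+\log_2m\le6m^{1/4}\), we get \(m^3\le(96\cdot2^rr^2)^4\). We also have \(n\le r(2m+1)\le3rm\), \(27\cdot96^4<2^{32}\) and \(r^{11}\le2^{2r+22}\). Thus
  \[
  n^3\le27\cdot96^4\cdot2^{4r}r^{11}\le2^{6r+54},
  \]
  that is, \(n\le4^{r+9}\).

  Finally, \(n\ge2^{16s+26}\) and~\eqref{main:bound} imply \(r\ge8s+4\). So the last assertion follows from~\eqref{main:rank} if \(n\equiv2\bmod4\), and from Browder's theorem~\cite{Browder:Homotopy_type} otherwise.
\end{proof}

\begin{remark}
  The bound is exponential only because of the relations. Assume that \(H^*(X;\Z)\) has no \(2\)-torsion. Then \(H^*(X;\F)\) has dimension~\(2^r\), and Lemma~\ref{lem:bar} shows that there are no relations. Proposition~\ref{pro:inequality} gives \(m\le4c+1\). So \(n\) is at most a constant times \(r^3\log(r+1)\). For such H-spaces, Theorem~\ref{the:main}.\eqref{main:rank} therefore applies as soon as \(s\) is less than a suitable constant times \((n/\log n)^{1/3}\).
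\end{remark}

\end{document}
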